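\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}[1]{\mathrm{C}_{#1}\mathrm{P}}

\title{On the Complexity of Multistage Stochastic Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multistage stochastic linear programs are a standard model of planning under uncertainty, in which real-valued decisions alternate with random observations and all costs and constraints are linear. Dyer and Stougie conjectured that solving such programs is PSPACE-hard even when the decisions have no effect on the probabilities. We prove the conjecture in a stronger form: the problem is EXP-complete, and so has no polynomial time algorithm, unconditionally. This holds even if every stage has constant size and observes one fair coin. For programs in which constraint violations carry a linear penalty, we show that approximating the optimal value is PSPACE-complete, and that fixed numbers of stages give exactly the levels of the counting hierarchy. With an infinite horizon the problem is undecidable, even without randomness. As a consequence, it is undecidable whether a single-path linear-constraint loop terminates from a given state.
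\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}
In a multistage stochastic linear program, a planner chooses a vector of real numbers, observes some random data, chooses another vector, and so on. Consecutive decisions are linked by linear constraints, and the goal is to minimize an expected linear cost. The model goes back to Dantzig~\cite{Dan55} and is widely used in energy planning, inventory control and finance.

Such a program can be solved by writing one linear program with a separate decision for every history of observations. Its size is exponential in the number of stages, and it is natural to ask whether this is avoidable. Two-stage programs are \#P-hard~\cite{DS06,HKW16}. For many stages, Dyer and Stougie~\cite{DS06} proved PSPACE-hardness of a nonstandard model in which the decisions change the probabilities of later observations. They conjectured that the standard model is PSPACE-hard too. In a similar spirit, Shapiro and Nemirovski~\cite{SN05} argued, from the behavior of sampling methods, that multistage programs are intractable even at moderate accuracy.

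The obstacle to proving such statements is convexity. An average of feasible policies is feasible, so a planner who is meant to choose a bit may choose $1/2$. The usual reductions from games rely on discrete moves and do not apply.

\subsection{Our Contributions}
\emph{We show that multistage stochastic linear programming is EXP-complete} (Theorem~\ref{thm:main}), which proves the conjecture of Dyer and Stougie. The hard instances have stages of constant size, and their only randomness is one fair coin per stage on the right-hand side. With $T$ stages they can be solved in time $2^{O(T)}$, and we prove that they cannot be solved in time $2^{o(T)}$. We are not aware of an earlier lower bound beyond \#P-hardness for the standard model.

Three further results describe the roles of accuracy and of the horizon.
\begin{itemize}
\item It is PSPACE-hard to distinguish value $0$ from value at least $1/2$, even when all coefficients lie in $\{-1,0,1\}$ and every stage is feasible whatever was decided before (Theorem~\ref{thm:approx}). This is a rigorous form of the thesis of Shapiro and Nemirovski.
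\item With a fixed number $T$ of observations, high-accuracy approximation is equivalent to the $T$-th level of the counting hierarchy (Theorem~\ref{thm:fixed}).
\item It is undecidable whether a given point starts an infinite path in a fixed convex polyhedral relation on $\R^8$ (Theorem~\ref{thm:inf}). Hence infinite-horizon programs are undecidable, and so is termination of single-path linear-constraint loops from a given state, over the reals, the rationals and the integers.
\end{itemize}

\subsection{Related Work}
A related argument appears in the work of Diakonikolas and Pavlou~\cite{DP19} on the inverse semivalue problem. They summarize the exponentially long truth table of a threshold function by a few linear statistics and study the polytope of these summaries. A threshold function maximizes the linear functional given by its own weights, the maximum is a Khintchine constant, and the shortfall of a competitor is a sum of nonnegative terms. So the summary determines the function, and a solution of the inverse problem can be used for verification. Their argument builds on Chow's theorem~\cite{Cho61} and on Gopalan, Nisan, and Roughgarden~\cite{GNR15}. We use an analogous uniqueness property to force discrete behavior in a convex program.

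On the algorithmic side, sampling gives approximation schemes for broad classes of stochastic programs with a fixed number of stages~\cite{SN05,SS12}. In fixed dimension, and under regularity assumptions, dual dynamic programming reaches accuracy $\epsilon$ with effort polynomial in $T$ and $1/\epsilon$~\cite{Lan22}. Exact solution is \#P-hard already for single-item inventory control~\cite{HKMOS09}. For discrete decisions, PSPACE-hardness goes back to Papadimitriou~\cite{Pap85}. The adversarial analogue of our problem is quantified linear programming, which Subramani~\cite{Sub07} showed to be coNP-hard. We show that it is EXP-complete as well.

A single-path linear-constraint loop repeatedly replaces its state $x$ by any $x'$ such that $(x,x')$ satisfies a fixed conjunction of linear inequalities. Ben-Amram, Genaim, and Masud~\cite{BGM12} proved that termination of integer loops with a precondition is EXPSPACE-hard. They obtained undecidability only for extensions of the model, for example with an irrational coefficient; see~\cite{BGOW25} for a survey of the open questions. Undecidability is also known for piecewise affine maps~\cite{KCG94} and for linear systems with nonconvex control sets~\cite{FOPSW19}. In contrast, our transition relation is a single rational polytope.

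\section{Preliminaries}

\paragraph{Notation}
We write $\alpha_+=\max(\alpha,0)$, and $\mathrm{Conv}(X)$ for the convex hull of $X$. Numerical inputs are rationals written in binary. The counting hierarchy is defined by $\CP{0}=\mathrm{P}$ and $\CP{k+1}=\mathrm{PP}^{\CP{k}}$.

\begin{definition}[Multistage Program]
Let $\xi_1,\dots,\xi_T$ be independent and uniform in $\{0,1\}^m$; their coordinates are called \emph{coins}. A \emph{policy} is a sequence of real vectors $x_0,\dots,x_T$ in which $x_t$ is a function of $\xi_1,\dots,\xi_t$. A \emph{multistage stochastic linear program} asks for a policy that minimizes $\E\sum_{t=0}^T c_t\cdot x_t$ subject to
\[
A_0x_0\ge b_0,\qquad A_tx_t+B_tx_{t-1}\ge b_t+H_t\xi_t\quad(1\le t\le T)
\]
for every outcome of the coins.
\end{definition}

\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Name:} MSLP

\smallskip
\textbf{Input:} A multistage stochastic linear program and $\theta\in\mathbb{Q}$.

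\smallskip
\textbf{Question:} Is there a feasible policy of expected cost at most $\theta$?
}}

\medskip
With one copy of $x_t$ for every value of $(\xi_1,\dots,\xi_t)$, this is a linear program of exponential size. So MSLP is in EXP. The same argument covers random matrices and costs with explicitly listed finite distributions.

\paragraph{Penalty Programs}
All our lower bounds hold for the following special case.

\begin{definition}[Penalty Program]
In a \emph{penalty program}, the only constraints are $x_t\in[0,1]^{d_t}$. The cost of stage $t$ is a sum of listed terms $\alpha(x_{t-1},x_t,\xi_t)_+$, where each $\alpha$ is affine (and depends only on $x_0$ if $t=0$). The \emph{value} is the minimum expected total cost.
\end{definition}

Replacing each term by a variable $y$ with $y\ge\alpha$ and $y\ge0$ gives a multistage stochastic linear program in which every stage is feasible, regardless of the past. To \emph{require} an inequality $\alpha\le0$ means to add the term $\alpha_+$; an equation counts as two inequalities. The minimum is attained, and every outcome has positive probability. So the value is $0$ if and only if some policy meets all requirements on all outcomes.

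\section{Main Result: Computational Intractability of Multistage Programs}

\subsection{Statement of Main Result and Proof Overview}

\begin{theorem}[Main Result]\label{thm:main}
MSLP is EXP-complete. More precisely, there are constants $K,c>0$ with the following property. Consider penalty programs with one coin, at most $K$ variables and at most $K$ terms per stage, and with integer coefficients of absolute value at most $K$. Deciding whether such a program has value $0$ is EXP-hard, and no deterministic Turing machine does so in time $O(2^{cT})$.
\end{theorem}

\paragraph{Proof Overview}
We make the policy write out the $N\times N$ computation table of a Turing machine, where $N$ is exponential in the number of stages. The coins select first a row and then a column, by bisection (Lemma~\ref{lem:bisect}). Each row must be passed from the branch that writes it to the branch that reads it. Only a constant number of real variables is available for this, and linear constraints cannot say that the symbols being read are Boolean.

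We therefore summarize a bit string by two numbers, its \emph{signature}. Fractional strings also have summaries, and all summaries together form a polygon. As in~\cite{DP19}, each Boolean object maximizes a linear functional of its own, and the shortfall of a competitor is bounded below by a sum of nonnegative terms. This gives an analogue of Chow's theorem: a Boolean string is determined by its signature among all fractional strings (Lemma~\ref{lem:unique}). The branch that reads a row has to solve the inverse problem for that row's signature. It can only do so with the true row, and so it also writes the true next row (Lemma~\ref{lem:row}).

Several ingredients are classical. Bisection by quantifiers appears in~\cite{SM73}, and Fischer and Rabin~\cite{FR74} stored exponentially long strings in real variables, using disjunctions and negations. Our relaxation of a product is McCormick's~\cite{McC76}. Polytopes with few facets and exponentially many vertices in a planar projection are known from the study of the simplex method~\cite{AZ99,GHOT13}, and the signature polygon is a projection of this kind.

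\subsection{Proof of Main Result}

\paragraph{Signature Polygon}
Let $S$ be the polytope of triples $\big((s,q),a,(s',q')\big)\in[0,1]^2\times[0,1]\times[0,1]^2$ for which some $z$ satisfies
\begin{equation}\label{eq:S}
4s'=s+3a,\qquad 16q'=q+6z+9a,\qquad 0\le z\le a,\qquad 0\le s-z\le 1-a .
\end{equation}

\begin{definition}[Runs and Signatures]
A \emph{run} on $a\in[0,1]^N$ is a sequence $\chi_0=(0,0),\chi_1,\dots,\chi_N$ with $(\chi_{j-1},a_j,\chi_j)\in S$ for all $j$. The \emph{signature} of $w\in\{0,1\}^N$ is
\[
\chi(w)=\big(\sigma(w),\sigma(w)^2\big),\qquad\text{where}\quad \sigma(w)=3\sum_{j=1}^N4^{\,j-N-1}w_j .
\]
\end{definition}

Prepending zeros to $w$ does not change its signature. The endpoints of all runs of length $N$ form a polygon. The next lemma shows that the functional $(s,q)\mapsto2\sigma(w)s-q$ is maximized over this polygon only by the run on $w$.

\begin{lemma}\label{lem:unique}
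Let $w\in\{0,1\}^N$ and $\sigma=\sigma(w)$.
\begin{enumerate}
\item[(i)] There is exactly one run on $w$, and it ends at $\chi(w)$.
\item[(ii)] If a run on $a\in[0,1]^N$ ends at $(s,q)$, then
\[
\sigma^2-(2\sigma s-q)\ \ge\ (s-\sigma)^2+3\sum_{j=1}^N16^{\,j-N-1}a_j(1-a_j).
\]
\item[(iii)] If a run on $a\in[0,1]^N$ ends at $\chi(w)$, then $a=w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two equations in (\ref{eq:S}) give
\begin{equation}\label{eq:defect}
16(q'-s'^2)=(q-s^2)+6(z-as)+9a(1-a).
\end{equation}
If $a\in\{0,1\}$, the inequalities in (\ref{eq:S}) hold exactly when $z=as$. Then $(s',q')$ is determined, and $q=s^2$ implies $q'=s'^2$. Part (i) follows by induction.

For general $a$ we have $z\ge0$ and $z\ge s+a-1$. Thus $as-z$ is at most $as$ and at most $(1-a)(1-s)$. Averaging these two bounds with weights $1-a$ and $a$ gives $as-z\le a(1-a)$. By (\ref{eq:defect}),
\[
16(q'-s'^2)\ge(q-s^2)+3a(1-a).
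\]
Hence the endpoint of a run satisfies $q-s^2\ge3\sum_j16^{\,j-N-1}a_j(1-a_j)$. Adding $(s-\sigma)^2$ to both sides proves (ii).

In (iii), the left side of (ii) is zero, so $a$ is Boolean. By (i), $\sigma(a)=\sigma(w)$, and comparing base-$4$ digits gives $a=w$.
\end{proof}

\paragraph{Computation Tables}
Fix a language $L\in\mathrm{DTIME}(2^{O(n)})$ that is EXP-hard and is not in $\mathrm{DTIME}(2^n)$. For instance, take the disjoint union of a padded EXP-complete language and a language given by the time hierarchy theorem. Fix a one-tape machine that decides $L$ in time $2^{O(n)}$. We let its tape be infinite to the left, with the input in the $n\ge1$ rightmost cells and the head on the rightmost cell. Before halting, the machine erases the tape and returns to that cell. After halting, its configuration no longer changes.

Choose $N=2^k$ larger than $n$ and the running time, with $k=O(n)$. A \emph{row} lists the contents of the $N$ rightmost cells, with the state recorded in the cell under the head. Encode the possible contents of a cell by elements of $\{0,1\}^\ell$, where $\ell$ is a constant and $0$ encodes a blank cell without the head. There is a fixed map $\rho:\{0,1\}^{3\ell}\to\{0,1\}^\ell$ such that the row $w^+$ following a row $w$ of the computation is given by
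\[
w^+_j=\rho(w_{j-1},w_j,w_{j+1}),\qquad\text{with } w_0=w_{N+1}=0 .
\]
A row consists of $\ell$ bit strings, called its tracks. We write $\chi(w)\in[0,1]^{2\ell}$ for the list of their signatures, and $S^\ell$ for the relation $S$ imposed on every track.

\paragraph{Verifying a Step by Inverting a Signature}
A \emph{scan state} is a tuple $(a,a',u,v)$ with $a,a'\in[0,1]^\ell$ and $u,v\in[0,1]^{2\ell}$. Let $R$ be the set of pairs of scan states of the form
\[
\big((a,a',u,v),\ (a',a'',u',v')\big)
\]
for which some $b\in[0,1]^\ell$ satisfies
\[
(a,a',a'',b)\in\mathrm{Conv}(\text{graph of }\rho),\qquad (u,a',u')\in S^\ell,\qquad (v,b,v')\in S^\ell .
\]
This is a rational polytope that does not depend on the input. Write $u\rightsquigarrow v$ if there are scan states $y_0,\dots,y_N$ with $(y_{j-1},y_j)\in R$ for all $j$ and
\begin{equation}\label{eq:ends}
y_0=(0,*,0,0),\qquad y_N=(*,0,u,v),
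\end{equation}
where $*$ denotes an unconstrained entry.

\begin{lemma}\label{lem:row}
For every row $w$ of the computation, $\chi(w)\rightsquigarrow v$ if and only if $v=\chi(w^+)$.
\end{lemma}

\begin{proof}
Suppose that $\chi(w)\rightsquigarrow v$. The scan states have the form $y_j=(a_j,a_{j+1},u_j,v_j)$ with $a_0=a_{N+1}=0$. Let $b_j$ be a witness for $(y_{j-1},y_j)\in R$. On every track, $u_0,\dots,u_N$ is a run on $a_1,\dots,a_N$, and $u_N=\chi(w)$. By Lemma~\ref{lem:unique}(iii), $a_j=w_j$ for all $j$.

Thus $(a_{j-1},a_j,a_{j+1})$ is a vertex of the cube, and the only point of $\mathrm{Conv}(\text{graph of }\rho)$ above it is the point of the graph. So $b_j=w_j^+$, and Lemma~\ref{lem:unique}(i) gives $v=\chi(w^+)$. For the converse, take $a_j=w_j$, $b_j=w_j^+$, and the runs on these strings.
\end{proof}

\paragraph{Exponentially Long Paths by Bisection}
A \emph{bisection block} consists of $k+1$ consecutive stages, numbered here $0,\dots,k$. Stage $i$ has variables $l_i,p_i,r_i\in[0,1]^D$. For $i\ge1$, with $\xi_i$ the coin of stage $i$, we require
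\[
\|(l_i,r_i)-(l_{i-1},p_{i-1})\|_\infty\le\xi_i,\qquad
\|(l_i,r_i)-(p_{i-1},r_{i-1})\|_\infty\le1-\xi_i .
\]
These are $8D$ linear inequalities. We call $(l_0,r_0)$ the \emph{input} of the block and $(l_k,r_k)$ its \emph{output}.

\begin{lemma}\label{lem:bisect}
Fix the coins up to stage $0$ of a block, and fix its input $(l,r)$. If a policy meets the requirements of the block, then its outputs on the $N=2^k$ outcomes of $(\xi_1,\dots,\xi_k)$, in lexicographic order, are
\[
(y_0,y_1),\ (y_1,y_2),\ \dots,\ (y_{N-1},y_N)
\]
for some $y_0,\dots,y_N\in[0,1]^D$ with $y_0=l$ and $y_N=r$. Every such sequence arises from a policy that meets the requirements.
\end{lemma}

\begin{proof}
We use induction on $k$; the case $k=0$ is trivial. The requirements of stage $1$ say exactly that $(l_1,r_1)=(l,p_0)$ if $\xi_1=0$, and $(l_1,r_1)=(p_0,r)$ if $\xi_1=1$. The point $p_0$ is the same in both cases, because it is chosen before $\xi_1$ is seen. So the two sequences given by the induction hypothesis join at $p_0$. Conversely, choose $p_0=y_{N/2}$ and recurse on the two halves.
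\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given an input of length $n$, let $w^0,w^1,\dots,w^N$ be the rows of the computation, and let $w^{\mathrm{acc}}$ be the accepting row. Only the last cell of $w^{\mathrm{acc}}$ is nonzero, so $\chi(w^{\mathrm{acc}})$ is a constant. We build a program with $T=n+2k$.
\begin{enumerate}
\item Stages $0,\dots,n$ ignore their coins. They have variables $u_0,\dots,u_n$, and we require $u_0=0$ and $(u_{j-1},w^0_{N-n+j},u_j)\in S^\ell$. The first $N-n$ cells of $w^0$ are zero, so this forces $u_n=\chi(w^0)$.
\item Stages $n,\dots,n+k$ form a bisection block with $D=2\ell$. Its input is required to be $(u_n,\chi(w^{\mathrm{acc}}))$. Denote its output by $(u,v)$.
\item Stages $n+k,\dots,n+2k$ form a bisection block on scan states. Its input is required to be a pair $(y_0,y_N)$ as in (\ref{eq:ends}), and its output is required to lie in $R$.
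\end{enumerate}
Every stage is taken from a fixed finite list. After clearing denominators, this gives the constant $K$.

By Lemma~\ref{lem:bisect}, the requirements of part 3 can be met from a given $(u,v)$ exactly when $u\rightsquigarrow v$. Applying the lemma again to part 2, the value is $0$ if and only if there is a chain
\[
\chi(w^0)=u^0\rightsquigarrow u^1\rightsquigarrow\dots\rightsquigarrow u^N=\chi(w^{\mathrm{acc}}).
\]
By Lemma~\ref{lem:row} and induction, there is exactly one chain of length $N$ starting at $\chi(w^0)$, namely $u^i=\chi(w^i)$. Since $\chi$ is injective, the value is $0$ if and only if $w^N=w^{\mathrm{acc}}$, that is, if and only if the input is in $L$.

The reduction runs in polynomial time, which proves EXP-hardness. Also $T\le Cn$ for a constant $C$. An algorithm with running time $O(2^{T/C})$ would therefore put $L$ in $\mathrm{DTIME}(2^n)$, contrary to the choice of $L$.
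\end{proof}

\paragraph{Quantified Linear Programs}
A quantified linear program is a sentence
\[
\exists x_0\ \forall\xi_1\in[0,1]\ \exists x_1\ \cdots\ \forall\xi_T\in[0,1]\ \exists x_T:\quad Ax+B\xi\le b ,
\]
where the $x_t$ are real vectors.

\begin{corollary}
Deciding quantified linear programs is EXP-complete.
\end{corollary}

\begin{proof}
Both kinds of quantifier preserve convexity, so every suffix of the sentence defines a convex set. Hence each $\forall\xi_t\in[0,1]$ may be replaced by $\forall\xi_t\in\{0,1\}$. The sentence then says that some policy satisfies the inequalities on all outcomes. This is a linear program of exponential size, and it includes the instances of Theorem~\ref{thm:main}.
\end{proof}

The policies in our reduction use numbers with exponentially many bits. A polynomial space search over moves of polynomial length therefore does not solve the exact problem. It does give approximate solutions, as we see next.

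\section{Approximation, Fixed Horizons, and Infinite Horizons}

\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Name:} Approximate MSLP

\smallskip
\textbf{Input:} A penalty program and a rational $\epsilon>0$, in binary.

\smallskip
\textbf{Question:} Compute the value of the program within additive error $\epsilon$.
}}

\subsection{Hardness of Approximation}

\begin{theorem}\label{thm:approx}
Approximate MSLP can be solved in polynomial space. It is PSPACE-hard to distinguish value $0$ from value at least $1/2$, even for penalty programs with one coin per stage and all coefficients in $\{-1,0,1\}$.
\end{theorem}

In the hard instances, the cost has polynomial range and a polynomial Lipschitz constant. So unless $\mathrm{BPP}=\mathrm{PSPACE}$, no randomized algorithm is polynomial in these quantities, the input size and $1/\epsilon$.

The proof does not use signatures. Instead, it arranges for fractional policies to be randomized strategies in a game. A \emph{path game} is a directed multigraph with layers $V_0=\{v_0\},V_1,\dots,V_T$. Each edge goes from some $V_{t-1}$ to $V_t$ and is labeled by a conjunction of literals in the coins $\xi_1,\dots,\xi_t$. It is \emph{open} if its label is true, and \emph{closed} otherwise. A traveler starts at $v_0$. In stage $t$ she sees $\xi_t$, and then crosses an open edge or gives up. She wins if she reaches $V_T$.

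\begin{lemma}\label{lem:game}
It is PSPACE-hard to distinguish path games that can be won with probability $1$ from path games in which every randomized strategy wins with probability at most $1/2$.
\end{lemma}

\begin{proof}
We encode Shen's version~\cite{She92} of the interactive proof for PSPACE~\cite{LFKN92,Sha92}. Take a quantified Boolean formula $Q_1z_1\cdots Q_nz_n\,\varphi$, where $\varphi$ is a CNF with at most three literals per clause. We may assume that every variable occurs at most three times. To achieve this, replace the occurrences of each variable by new innermost existential variables, and link these and the original by a cycle of implications.

Let $J=\sum_{i=1}^n(i+1)$, and let $\F$ be a field of size $2^\kappa\in[6J,12J)$. Represent a clause by $1-\prod_\lambda(1-\lambda)$, where $\lambda$ runs over its literals, written as $z_i$ or $1-z_i$. The product $\Phi$ of the clause polynomials has degree at most $3$ in each variable.

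We use operators that replace a polynomial $P$ by $\Gamma(z_i,P|_{z_i=0},P|_{z_i=1})$. Here $\Gamma(z,\alpha,\beta)$ equals $\alpha\beta$ for $\forall z_i$, equals $\alpha+\beta-\alpha\beta$ for $\exists z_i$, and equals $(1-z)\alpha+z\beta$ for the linearization $L_i$. Consider the list of $J$ operators
\[
Q_1,\ L_1,\quad Q_2,\ L_1,\ L_2,\quad\dots,\quad Q_n,\ L_1,\ \dots,\ L_n .
\]
Let the $j$-th operator act on $z_{i_j}$ through $\Gamma_j$. Put $P_J=\Phi$, and obtain $P_{j-1}$ by applying the $j$-th operator to $P_j$. Quantifiers are only applied to multilinear polynomials, so every $P_j$ has degree at most $3$ in each variable. The constant $P_0$ is the truth value of the formula.

The game has $J$ rounds of $\kappa+1$ stages each. The last $\kappa$ coins of round $j$ form a uniform element $\omega_j\in\F$. Put $r^0=0\in\F^n$, and obtain $r^j$ from $r^{j-1}$ by replacing coordinate $i_j$ with $\omega_j$. These points depend only on the coins.

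The traveler enters round $j$ at a node named by an element $\nu_{j-1}\in\F$, where $\nu_0=1$. In the first stage she may move to any node named by a univariate polynomial $h$ of degree at most $3$ with
\[
\Gamma_j\big(r^{j-1}_{i_j},h(0),h(1)\big)=\nu_{j-1}.
\]
She keeps $h$ until the last stage of the round, when she must move to $\nu_j=h(\omega_j)$. After round $J$ there is one stage per clause. Here her node records $\nu_J$ and the product of the clause polynomials at $r^J$ handled so far. A last edge is present only if the full product equals $\nu_J$.

Every layer has at most $|\F|^4$ nodes. Whether a move is allowed depends on at most $3\kappa$ coins, which are in fixed positions and have already been seen. We include one parallel edge for each assignment to these coins that allows the move. The game thus has polynomial size.

Let $h_j^*$ be $P_j$ with all variables other than $z_{i_j}$ set as in $r^{j-1}$. If the formula is true, playing $h_j^*$ maintains $\nu_j=P_j(r^j)$ and always wins. If it is false, then $\nu_0\ne P_0$. Whenever $\nu_{j-1}\ne P_{j-1}(r^{j-1})$, every allowed $h$ differs from $h_j^*$. Since $h$ is chosen before $\omega_j$ is seen, we then have $\nu_j=P_j(r^j)$ with probability at most $3/|\F|$. Winning requires $\nu_J=P_J(r^J)$, so it has probability at most $3J/|\F|\le1/2$.
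\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $W$ be the sum of the absolute values of all coefficients. Rounding the decisions of a policy down to multiples of $2^{-p}$ gives a policy whose cost differs by at most $2^{-p}W$. For polynomial $p$, the optimum over such policies is computed in polynomial space by depth-first backward induction. This proves the first claim.

Now take a path game with $M$ edges. Stage $t$ has a variable $x_e$ for each edge $e$ into $V_t$, and variables $y_t=(y_{t,1},\dots,y_{t,t})$ that store the coins. Let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be the sums of $x_e$ over the edges entering and leaving $v$, with $\mathrm{in}(v_0)=1$. We require:
\begin{itemize}
\item $y_{t,t}=\xi_t$, and $y_{t,i}=y_{t-1,i}$ for $i<t$, each repeated $M$ times;
\item $x_e\le\lambda(y_t)$ for each edge $e$ into $V_t$ and each literal $\lambda$ in its label;
\item $\mathrm{in}(v)\le\mathrm{out}(v)$ for each $v\notin V_T$.
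\end{itemize}
All coefficients lie in $\{-1,0,1\}$. A strategy that always wins gives a policy of cost $0$.

Conversely, fix a policy and an outcome of the coins. Let $\Delta$ be the total violation of one copy of the first group of requirements. Then $|y_{t,i}-\xi_i|\le\Delta$ for all $i\le t$. A closed edge $e$ has a false literal $\lambda$, so $x_e\le(x_e-\lambda(y_t))_++\Delta$. Hence the cost on this outcome is at least
\begin{equation}\label{eq:loss}
\sum_{v\notin V_T}\big(\mathrm{in}(v)-\mathrm{out}(v)\big)_++\sum_{e\text{ closed}}x_e .
\end{equation}
Put $\mu(v)=\max(\mathrm{in}(v),\mathrm{out}(v))$. Let a traveler at $v$ take each open edge $e$ with probability $x_e/\mu(v)$, and give up otherwise. This uses only coins that she has seen.

Given the outcome, induction on the layers shows that she visits $v$ with probability at most $\mathrm{in}(v)$ and crosses $e$ with probability at most $x_e$. In particular, she never visits a node with $\mu(v)=0$. She gives up at $v$ with probability at most $\mu(v)-\sum_e x_e$, where $e$ runs over the open edges leaving $v$. These bounds add up to (\ref{eq:loss}). So her probability of losing is at most the expected cost of the policy, and Lemma~\ref{lem:game} completes the proof.
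\end{proof}

\subsection{A Fixed Number of Stages}

\begin{theorem}\label{thm:fixed}
Fix $T\ge1$, and let the number $m$ of coins per stage be part of the input. Then Approximate MSLP is solvable in polynomial time with a $\CP{T}$ oracle, and it is $\CP{T}$-hard under Turing reductions.
\end{theorem}

Here we draw on~\cite{DP19}. We nest $T$ optimization problems of Khintchine type, read off the answer from a difference of optimal values, and use the ellipsoid method for the upper bound. The basic identity is that for random variables $Z$ and $b\in[0,1]$, and for $f=\mathbf{1}[Z>0]$,
\begin{equation}\label{eq:gap}
\E[fZ]-\E[bZ]=\E\big[|Z|\,|b-f|\big].
\end{equation}

\begin{proof}
\emph{Hardness.} Given a circuit with $G$ NAND gates that computes $f_T(\xi_1,\dots,\xi_T)\in\{0,1\}$, define for $t=T,\dots,1$
\[
p_{t-1}=\E[f_t\mid\xi_1,\dots,\xi_{t-1}],\qquad f_{t-1}=\mathbf{1}[p_{t-1}>1/2].
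\]
Computing $f_0$ is $\CP{T}$-hard, since $\CP{T}$ consists of the languages defined by $T$ majority quantifiers in front of a polynomial time predicate~\cite{Wag86,Tor91}.

Stage $t$ has a variable $b_t$ and stores all coins seen so far, by the same equations as in the previous proof. Stage $T$ also has a variable for each gate, and $b_T$ is the output gate. For $g=\mathrm{NAND}(g_1,g_2)$ we use the inequalities $g\ge1-g_1$, $g\ge1-g_2$ and $g\le2-g_1-g_2$. Let $\Delta$ be the total violation of the storage equations and the gate inequalities. Each stored coin has error at most $\Delta$. The error of a gate is at most $\Delta$ plus the errors of its two inputs. Hence $|b_T-f_T|\le3^G\Delta$.

Put $M=2^m$. For $\gamma\in\{0,1\}$, consider the penalty program with total cost
\[
\gamma b_0+\sum_{t=1}^TM^t\Big(|b_t-b_{t-1}|+\frac{b_{t-1}}{M}\Big)+3^GM^T\Delta .
\]
We claim that the \emph{honest} policy, which has $\Delta=0$ and $b_t=f_t$, is optimal. Take any policy and put $e_t=\E|b_t-f_t|$. The variable $Z_{t-1}=2p_{t-1}-1-1/M$ is an odd multiple of $1/M$, and $f_{t-1}=\mathbf{1}[Z_{t-1}>0]$. Since $f_t$ is Boolean,
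\[
\E\Big[|f_t-b_{t-1}|+\frac{b_{t-1}}M\Big]=\E[p_{t-1}]-\E[b_{t-1}Z_{t-1}].
\]
By (\ref{eq:gap}), this exceeds its honest value by at least $e_{t-1}/M$. Replacing $f_t$ by $b_t$ lowers the left side by at most $e_t$. So the expected cost of the policy exceeds the honest cost by at least
\[
-\gamma e_0+\sum_{t=1}^T\big(M^{t-1}e_{t-1}-M^te_t\big)+M^Te_T=(1-\gamma)e_0\ge0 .
\]
This proves the claim. The values for $\gamma=1$ and $\gamma=0$ therefore differ by exactly $f_0$, and two queries with $\epsilon=1/5$ determine $f_0$.

\emph{Upper bound.} Let $c_t$ be the cost function of stage $t$. Put $U_{T+1}=0$ and
\[
U_t(x)=\E_{\xi_t}\min_{y\in[0,1]^{d_t}}\big[c_t(x,y,\xi_t)+U_{t+1}(y)\big].
\]
These functions are finite and convex on the whole space. Their Lipschitz constants are bounded by the sum of the absolute values of the coefficients. A convex function with a known Lipschitz bound can be minimized over a cube to any given number of bits in polynomial time, given an oracle that evaluates it to any given number of bits~\cite[Theorem 4.3.13]{GLS88}.

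Suppose that $U_{t+1}$ can be evaluated in this sense in polynomial time with a $\CP{T-t}$ oracle. Then so can the inner minimum. Round it to a nonnegative multiple of a small power of $2$. Up to scaling, the sum over $\xi_t$ is then a \#P function relative to that oracle, and so it is computable with a $\CP{T-t+1}$ oracle. By induction over the constantly many stages, $U_1$ can be evaluated with a $\CP{T}$ oracle. Minimizing $c_0+U_1$ gives the value.
\end{proof}

\subsection{An Infinite Horizon}

\begin{theorem}\label{thm:inf}
There is a fixed rational polytope $P\subseteq[0,1]^8\times[0,1]^8$ for which the following is undecidable: given $x_0\in\mathbb{Q}^8$, is there an infinite sequence $x_0,x_1,\dots$ with $(x_t,x_{t+1})\in P$ for all $t$?
\end{theorem}

We again use two statistics to single out a Boolean sequence among all fractional ones. This time the sequence is $0,\dots,0,1$, and it serves as a timer. For an integer $c\ge0$, put $e(c)=(3^{-c},9^{-c})$. Let $\Lambda=\mathrm{diag}(3,9)$.

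\begin{lemma}\label{lem:timer}
Suppose that $s_0=e(c)$ and that, for $0\le t\le c$,
\[
s_t=a_t\,e(0)+\Lambda^{-1}r_t,\qquad s_{t+1}=r_t+z_t,
\]
where $a_t\in[0,1]$, $r_t\in[0,1-a_t]^2$ and $z_t\in[0,a_t]^2$. Then $a_0=\dots=a_{c-1}=0$ and $a_c=1$.
\end{lemma}

\begin{proof}
Put $\eta=1-a_c$ and $A=\sum_{t<c}3^{c-1-t}a_t$. In the coordinate that $\Lambda$ multiplies by $B\in\{3,9\}$, we have $s_{t+1}=Bs_t-(Ba_t-z_t)$ and $B^cs_0=1$. So in that coordinate,
\[
\eta-\frac{r_c}{B}=1-s_c=\sum_{t<c}B^{c-1-t}(Ba_t-z_t).
\]
For $B=3$, the left side is at least $2\eta/3$ and the right side is at most $3A$. For $B=9$, the left side is at most $\eta$ and the right side is at least $8A$. Thus $8A\le\eta\le9A/2$, which forces $A=\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Fix a two-counter machine whose halting problem, given the initial counter values, is undecidable~\cite{Min67}. An instruction either halts, or increments a counter, or tests a counter. A test jumps to one instruction if the counter is zero; otherwise it decrements the counter and jumps to another.

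We use a \emph{label} $I$ for each instruction, and an additional label $I^?$ for each test. Identify the labels with distinct points $e(j)$. These lie on a parabola, so none is a convex combination of the others. A state is a tuple $(s,u_1,u_2,p)\in([0,1]^2)^4$, consisting of a timer, two counters and a label. Each line of the following table defines a polytope of pairs of states, called a \emph{mode}. Primes refer to the second state, and components that are not mentioned stay unchanged.
\begin{center}
\begin{tabular}{lll}
Value of $p$ & Kind & Conditions\\\hline
any instruction $I$ & wait & $s'=\Lambda s$\\
$I$, an increment of counter $i$ & fire & $s=e(0)$,\ \ $u_i'=\Lambda^{-1}u_i$,\ \ $p'=$ next instruction\\
$I$, a test of counter $i$ & fire & $s=e(0)$,\ \ $s'=u_i$,\ \ $p'=I^?$\\
$I^?$, for a test of counter $i$ & fire & $s=e(0)$,\ \ $p'=$ zero branch\\
$I^?$, for a test of counter $i$ & wait & $s'=\Lambda s$,\ \ $u_i'=\Lambda u_i$,\ \ $p'=$ nonzero branch
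\end{tabular}
\end{center}
Let $P$ be the convex hull of the union of all modes. For initial counter values $c_1,c_2$ and initial instruction $I_0$, put $x_0=(e(0),e(c_1),e(c_2),I_0)$.

Each label has at most one mode of each kind. The \emph{honest path} from $x_0$ fires when $s=e(0)$ and waits otherwise. Along it, the timer and both counters always have the form $e(c)$. A test copies its counter into the timer, takes the correct branch in the next step, and then waits until the timer returns to $e(0)$. So the honest path simulates the machine. It is infinite if the machine does not halt. Otherwise it ends at a halting instruction with $s=e(0)$, where there is no fire mode.

It remains to show that every infinite path in $P$ from $x_0$ is honest. Write each pair $(x_t,x_{t+1})$ as a convex combination of at most one point from each mode, and let $a_t$ be the total weight of the fire modes. Let $r_t$ and $z_t$ be the weighted sums of $s'$ over the wait modes and the fire modes, respectively. The timers then satisfy the relations of Lemma~\ref{lem:timer} at all times.

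Suppose that $x_t$ is the honest state, with timer $e(c)$. Its label is an extreme point among the labels, so only its own modes have positive weight. Lemma~\ref{lem:timer}, applied from time $t$, gives $a_t=1$ if $c=0$ and $a_t=0$ if $c>0$. Thus the honest mode exists and has weight $1$, and $x_{t+1}$ is honest too. So an infinite path exists if and only if the machine does not halt.
\end{proof}

\begin{corollary}
The following problems are undecidable.
\begin{enumerate}
\item[(i)] Deciding whether an infinite-horizon penalty program with identical stages, no coins, discount factor $1/2$ and a given initial state has value $0$.
\item[(ii)] Deciding whether a single-path linear-constraint loop terminates from a given state. This holds for a fixed loop with $8$ variables over $\R$ or $\mathbb{Q}$, and for a fixed loop with $9$ variables over $\mathbb{Z}$.
\end{enumerate}
\end{corollary}

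\begin{proof}
Write $P=\{(x,x'):Ax+A'x'\le b\}$ with integer data. For (i), require these inequalities at every stage. The discounted cost is continuous on the compact space of sequences in $[0,1]^8$. So the value is $0$ exactly when an infinite path exists.

For (ii), the real and rational cases follow because the honest path is rational. Over $\mathbb{Z}$, use variables $(X,h)$ with the constraints $h'=9h$ and $9AX+A'X'\le9hb$. Start at $(h_0x_0,h_0)$, where $h_0$ is a power of $9$ that clears the denominators of $x_0$ and of all labels. An infinite execution gives the infinite path $X_t/h_t$ in $P$. Conversely, an honest step divides each timer or counter coordinate by at most $9$, so $9^th_0x_t$ is integral along the honest path. Hence an infinite honest path gives an infinite execution.
\end{proof}

\section{Conclusions}
Convexity does not make sequential decision problems easy, because two linear statistics can force a fractional sequence to equal a prescribed Boolean one. Using this, we proved that multistage stochastic linear programming is EXP-complete with stages of constant size, and undecidable over an infinite horizon. We also located the approximate problem in PSPACE and in the counting hierarchy.

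Several questions remain. What is the smallest dimension in which Theorems~\ref{thm:main} and~\ref{thm:inf} hold? What is the complexity of the exact problem with a fixed number of stages? Finally, our results do not address termination of linear-constraint loops from \emph{all} initial states, since the polytope $P$ has fixed points off the honest path.

\begin{thebibliography}{HKMOS09}
\small
\bibitem[AZ99]{AZ99} N.~Amenta and G.~M. Ziegler. Deformed products and maximal shadows of polytopes. \emph{Contemp. Math.} 223, 1999.
\bibitem[BGM12]{BGM12} A.~M. Ben-Amram, S.~Genaim, and A.~N. Masud. On the termination of integer loops. \emph{ACM Trans. Program. Lang. Syst.} 34, 2012.
\bibitem[BGOW25]{BGOW25} A.~M. Ben-Amram, S.~Genaim, J.~Ouaknine, and J.~Worrell. Termination analysis of linear-constraint programs. Preprint, 2025.
\bibitem[Cho61]{Cho61} C.~K. Chow. On the characterization of threshold functions. \emph{Symposium on Switching Circuit Theory and Logical Design}, 1961.
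\bibitem[Dan55]{Dan55} G.~B. Dantzig. Linear programming under uncertainty. \emph{Management Sci.} 1, 1955.
\bibitem[DP19]{DP19} I.~Diakonikolas and C.~Pavlou. On the complexity of the inverse semivalue problem for weighted voting games. \emph{AAAI}, 2019.
\bibitem[DS06]{DS06} M.~Dyer and L.~Stougie. Computational complexity of stochastic programming problems. \emph{Math. Program.} 106, 2006.
\bibitem[FOPSW19]{FOPSW19} N.~Fijalkow, J.~Ouaknine, A.~Pouly, J.~Sousa-Pinto, and J.~Worrell. On the decidability of reachability in linear time-invariant systems. \emph{HSCC}, 2019.
\bibitem[FR74]{FR74} M.~J. Fischer and M.~O. Rabin. Super-exponential complexity of Presburger arithmetic. \emph{SIAM--AMS Proc.} 7, 1974.
\bibitem[GHOT13]{GHOT13} B.~G\"artner, C.~Helbling, Y.~Ota, and T.~Takahashi. Large shadows from sparse inequalities. Preprint, 2013.
\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
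\bibitem[GNR15]{GNR15} P.~Gopalan, N.~Nisan, and T.~Roughgarden. Public projects, Boolean functions, and the borders of Border's theorem. \emph{EC}, 2015.
\bibitem[HKMOS09]{HKMOS09} N.~Halman, D.~Klabjan, M.~Mostagir, J.~Orlin, and D.~Simchi-Levi. A fully polynomial-time approximation scheme for single-item stochastic inventory control with discrete demand. \emph{Math. Oper. Res.} 34, 2009.
\bibitem[HKW16]{HKW16} G.~A. Hanasusanto, D.~Kuhn, and W.~Wiesemann. A comment on ``Computational complexity of stochastic programming problems''. \emph{Math. Program.} 159, 2016.
\bibitem[KCG94]{KCG94} P.~Koiran, M.~Cosnard, and M.~Garzon. Computability with low-dimensional dynamical systems. \emph{Theoret. Comput. Sci.} 132, 1994.
\bibitem[Lan22]{Lan22} G.~Lan. Complexity of stochastic dual dynamic programming. \emph{Math. Program.} 191, 2022.
\bibitem[LFKN92]{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM} 39, 1992.
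\bibitem[McC76]{McC76} G.~P. McCormick. Computability of global solutions to factorable nonconvex programs: Part I. \emph{Math. Program.} 10, 1976.
\bibitem[Min67]{Min67} M.~Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.
\bibitem[Pap85]{Pap85} C.~H. Papadimitriou. Games against nature. \emph{J. Comput. System Sci.} 31, 1985.
\bibitem[Sha92]{Sha92} A.~Shamir. IP = PSPACE. \emph{J. ACM} 39, 1992.
\bibitem[She92]{She92} A.~Shen. IP = PSPACE: simplified proof. \emph{J. ACM} 39, 1992.
\bibitem[SM73]{SM73} L.~J. Stockmeyer and A.~R. Meyer. Word problems requiring exponential time. \emph{STOC}, 1973.
\bibitem[SN05]{SN05} A.~Shapiro and A.~Nemirovski. On complexity of stochastic programming problems. In \emph{Continuous Optimization}, Springer, 2005.
\bibitem[SS12]{SS12} C.~Swamy and D.~B. Shmoys. Sampling-based approximation algorithms for multistage stochastic optimization. \emph{SIAM J. Comput.} 41, 2012.
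\bibitem[Sub07]{Sub07} K.~Subramani. On a decision procedure for quantified linear programs. \emph{Ann. Math. Artif. Intell.} 51, 2007.
\bibitem[Tor91]{Tor91} J.~Tor\'an. Complexity classes defined by counting quantifiers. \emph{J. ACM} 38, 1991.
\bibitem[Wag86]{Wag86} K.~W. Wagner. The complexity of combinatorial problems with succinct input representation. \emph{Acta Inform.} 23, 1986.
\end{thebibliography}

\end{document}
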